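\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2cm,bottom=2cm,left=2.8cm,right=2.8cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[linktocpage]{hyperref}
\setlist{noitemsep}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{restatedinner}{}
\newenvironment{restated}[1]{\renewcommand\therestatedinner{#1}\restatedinner}{\endrestatedinner}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Setting}[Th]{Setting}
\newtheorem{Ex}[Th]{Example}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Am}{\mathrm{Am}}
\newcommand{\wid}{\mathrm{wd}}
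\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\DD}{\mathbb D}
\newcommand{\KK}{\mathbb K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Measurable embeddings into $\Out(F_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $N\ge4$, we prove that every measurable embedding of $\Out(F_N)$ into itself is a measure equivalence. More generally, let $H$ be a subgroup of $\Out(F_N)$ containing the Torelli subgroup, a term of the Andreadakis--Johnson filtration, or the kernel of the outer action on a free Burnside group. We show that every measurable embedding of $H$ into $\Out(F_N)$ comes from a conjugation. It follows that all these groups are superrigid for measure equivalence.
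\end{abstract}

\tableofcontents

\section*{Introduction}

The outer automorphism group of a free group is rigid both as an abstract group and as a measured one. On the algebraic side, Farb and Handel \cite{FH} proved that for $N\ge4$, an injective homomorphism from a finite-index subgroup of $\Out(F_N)$ to $\Out(F_N)$ is a conjugation. In particular, $\Out(F_N)$ is co-Hopfian. Hensel, Horbez and Wade \cite{HHW} extended this to many subgroups of infinite index, such as the Torelli subgroup. On the measured side, Guirardel and Horbez \cite{GH} proved that for $N\ge3$, every countable group measure equivalent to $\Out(F_N)$ is virtually isomorphic to it. Their theorem concerns equivalences rather than embeddings, and does not cover subgroups of infinite index. The purpose of this paper is to obtain the full measured counterpart of the algebraic results.

Let $H$ and $\Gamma$ be countable groups. A \emph{measurable embedding coupling} of $H$ into $\Gamma$ is a standard measured space $\Omega$ with a measure-preserving action of $\Gamma\times H$ such that
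\begin{itemize}
\item each of $\Gamma$ and $H$ acts freely, with a measurable fundamental domain;
\item the fundamental domain of $\Gamma$ has finite positive measure.
\end{itemize}
If there is one, $H$ \emph{measurably embeds} into $\Gamma$. If the fundamental domain of $H$ has finite measure too, $\Omega$ is a \emph{measure equivalence coupling}.

Measurable embeddings are much more abundant than injective homomorphisms. Every amenable group measurably embeds into $\Z$ \cite{OW}, and $F_2$ measurably embeds into every nonamenable group \cite{GabL}. Rigidity results for them are recent. Abgrall, Gurieva and Horbez \cite{AGH} studied them between square-free right-angled Artin groups. Gurieva \cite{Gur}, building on Kida's work \cite{Kid10}, proved that every self measurable embedding of the mapping class group of a surface of complexity at least $2$ is a measure equivalence. Our first result is the corresponding statement for free groups.

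\begin{Theorem}\label{thm:cohopf}
Let $N\ge4$. Every measurable embedding coupling of $\Out(F_N)$ into itself is a measure equivalence coupling.
\end{Theorem}

This follows from a classification that applies to much smaller source groups. Fix a basis $x_1,\dots,x_N$ of $F_N$. For $w\in\gen{x_1,x_2}$, let $\tau_w\in\Out(F_N)$ send $x_3$ to $x_3w$ and fix the other basis elements. We call $H\le\Out(F_N)$ \emph{twist-saturated} if, for some $w\ne1$, it contains every conjugate of $\tau_w$ in $\Out(F_N)$. Any overgroup of one of the following is twist-saturated:
\begin{itemize}
\item a subgroup of finite index;
\item the Torelli subgroup $\ker(\Out(F_N)\to\mathrm{GL}_N(\Z))$;
\item a term of the Andreadakis--Johnson filtration, i.e.\ the kernel of the outer action on a free nilpotent quotient of $F_N$;
\item the kernel of the outer action on a free Burnside quotient of $F_N$.
\end{itemize}

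\begin{Theorem}\label{thm:main}
Let $N\ge4$, let $H\le\Out(F_N)$ be twist-saturated, and let $\Gamma\le\Out(F_N)$ be any subgroup. For every measurable embedding coupling $\Omega$ of $H$ into $\Gamma$, there is a measurable map $\Phi:\Omega\to\Out(F_N)$ such that
$$\Phi((\gamma,h)\omega)=\gamma\,\Phi(\omega)\,h^{-1}$$
for all $\gamma\in\Gamma$, $h\in H$ and almost every $\omega$. In particular, $H$ measurably embeds into $\Gamma$ if and only if a finite-index subgroup of $H$ is conjugate into $\Gamma$.
\end{Theorem}

Two groups are \emph{virtually isomorphic} if they become isomorphic after passing to finite-index subgroups and dividing by finite normal subgroups. The next statement is, to our knowledge, new for every twist-saturated subgroup of infinite index, starting with the Torelli subgroup. For Torelli groups of surfaces, measure equivalence superrigidity is due to Chifan and Kida \cite{CK}.

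\begin{Corollary}\label{cor:ME}
Let $N\ge4$ and let $H\le\Out(F_N)$ be twist-saturated. Every countable group $\Lambda$ that is measure equivalent to $H$ is virtually isomorphic to $H$. If $H$ is normal, it is enough to assume that $\Lambda$ and $H$ measurably embed into each other.
\end{Corollary}

For $H=\Out(F_N)$, this reproves the theorem of \cite{GH} when $N\ge4$. The proof does not use that paper, and needs none of the canonical splittings constructed there. We also obtain rigidity for inclusions of orbits.

\begin{Corollary}\label{cor:orbits}
Let $N\ge4$, and let $H$ and $\Gamma$ be two copies of a twist-saturated normal subgroup of $\Out(F_N)$, acting freely on a standard probability space $X$ and preserving the measure. If $Hx\subseteq\Gamma x$ for almost every $x$, then $Hx=\Gamma x$ for almost every $x$.
\end{Corollary}

Horbez and Wade \cite{HW} showed that a direct product of nonabelian free groups in $\Out(F_N)$ has at most $2N-4$ factors. Along the way we prove that measurable embeddings obey the same bound.

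\begin{Theorem}\label{thm:rank}
Let $N\ge3$. The direct product of $k$ copies of $F_2$ measurably embeds into $\Out(F_N)$ if and only if $k\le2N-4$.
\end{Theorem}

Theorem~\ref{thm:cohopf} fails for $N=2$, since $\Out(F_2)$ is virtually free. We leave the case $N=3$ open.

\medbreak
The proof in \cite{GH} recognises stabilisers of splittings by properties that can be read on either side of a measure equivalence. An embedding has no such symmetry. As in \cite{Gur}, and as in the algebraic setting of \cite{HHW}, we replace it by the extremality of direct products with as many factors as possible. The model is a free splitting whose quotient graph is a rose with $N-2$ petals. Its twists form a product of $2N-4$ copies of $F_2$. Bridson and Wade \cite{BW} proved that every product of $2N-4$ nonabelian free groups in $\Out(F_N)$ preserves such a rose. Our central step, Proposition~\ref{prop:rose}, is a measured version of their theorem.

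The algebraic proofs proceed by induction through extensions with free kernels. At each step, a factor with abelian image in the quotient is replaced by its commutator subgroup, which lies in the kernel. This is not available for cocycles: the kernel of a cocycle on one factor need not be invariant under the other factors. We count instead how many factors must be deleted to make the cocycle amenable, a number we call its \emph{width}. Actions on trees control the width as long as there are invariant free splittings at every step of the induction. To produce these splittings, we play the amenability of the action on arational trees \cite{BGH,GHL} against the nonvanishing of the top $\ell^2$-Betti number of a product of free groups \cite{Gab}.

A measurable embedding thus gives, almost everywhere, a self-map of the set of rank-two groups of twists. The diagonal in a product of two such groups is again one of them. We use this to show that the map descends to nonseparating free splittings and commutes with Nielsen moves. It is therefore given by an element of $\Out(F_N)$.

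\paragraph{Structure of the paper.} Section~\ref{sec:split} contains the combinatorics of free splittings and twists. Section~\ref{sec:coc} introduces cocycles and their width, and proves the $\ell^2$-obstruction. Section~\ref{sec:prod} describes cocycles from maximal direct products to $\Out(F_N)$. Section~\ref{sec:rig} proves the cocycle form of Theorem~\ref{thm:main}, from which Section~\ref{sec:concl} derives the statements above.

\section{Free splittings and combinatorics of twists}\label{sec:split}

Throughout the paper, $N\ge3$ and $G=\Out(F_N)$.

\subsection{Roses and their twists}

A \emph{free splitting} of a free group is a minimal action on a simplicial tree with trivial edge stabilisers. Two splittings are \emph{compatible} if they have a common refinement. Pairwise compatible one-edge free splittings are the one-edge collapses of a single splitting \cite[Appendix~A]{GLjsj}, so there are at most $3N-3$ of them. A one-edge free splitting is determined by the conjugacy classes of its vertex groups.

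A \emph{rose} is a free splitting $R$ of $F_N$ with one orbit of vertices. Its orbits of edges are its \emph{petals} and its orbits of oriented edges are its \emph{directions}. The direction opposite to $h$ is $\bar h$. If $R$ has $j$ petals, the stabiliser $A$ of a vertex $v$ has rank $N-j$. We allow $j=0$. Let $G_R\le G$ be the subgroup preserving $R$ and each of its directions.

For each direction $h$, choose an edge $e_h$ in $h$ that ends at $v$. An element of $G_R$ has a unique representative in $\Aut(F_N)$ whose induced automorphism of the tree fixes $e_h$. Restricting it to $A$ gives a homomorphism
$$\theta_h:G_R\longrightarrow\Aut(A).$$
If $1\le j\le N-2$, the \emph{coordinates} $\theta_h$ identify $G_R$ with the group of $2j$-tuples of automorphisms of $A$ that have the same outer class (see \cite{Lev}). Similarly, the subgroup of $G$ preserving a splitting $F_N=A*A'$ and its two orbits of vertices is $\Aut(A)\times\Aut(A')$.

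The \emph{twist group} $T_{R,h}$ is the intersection of the kernels of the $\theta_g$ with $g\ne h$. It is isomorphic to $A$. In a basis adapted to $R$, it consists of the automorphisms $x\mapsto xa$ with $a\in A$, where $x$ is the letter corresponding to $h$. The twist groups of $R$ generate their direct product.

A \emph{sphere} is a rose with one petal, together with one of its two directions. We write $\cS$ for the set of spheres. For $s\in\cS$, we write $\bar s$ for the opposite sphere, $A_s$ for a vertex group, and $T_s$ for the twist group of the chosen direction. Each direction $h$ of a rose $R$ defines a sphere $s_h$, by collapsing the other petals, and $T_{R,h}$ is a free factor of $T_{s_h}$.

A \emph{turn} of $R$ is a pair of distinct edges ending at the same vertex. Every turn is a translate of some $\{e_g,be_h\}$ with $b\in A$, and we denote its orbit by $(g,b,h)$.

\begin{Lemma}\label{lem:turn}
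Let $R$ be a rose with at most $N-2$ petals and let $C\le\prod_hT_{R,h}\simeq\prod_hA$. Suppose that $C$ preserves the conjugacy class of an element that is hyperbolic in $R$. Then every turn $(g,b,h)$ on its axis satisfies $a_g=ba_hb^{-1}$ for all $(a_h)_h\in C$.
\end{Lemma}

\begin{proof}
The element $(a_h)_h$ sends $(g,b,h)$ to $(g,a_gba_h^{-1},h)$. It permutes the finitely many orbits of turns on the axis, so $a_g^n=ba_h^nb^{-1}$ for some $n\ge1$. Roots are unique in $A$.
\end{proof}

\begin{Lemma}\label{lem:fixed}
Let $s\in\cS$ and let $C\le T_s$ be nonabelian. A conjugacy class is $C$-invariant if and only if it is elliptic in $s$. Consequently $T_s\cap T_r$ is cyclic for every sphere $r\ne s$.
\end{Lemma}

\begin{proof}
Elliptic classes are invariant. Let $h$ be the direction of $s$. Any axis contains a turn $(h,b,\bar h)$, or a turn $(h,b,h)$ with $b\neq1$. If the class is invariant, Lemma~\ref{lem:turn} makes $C$ trivial in the first case, and makes it centralise $b$ in the second. Both are impossible.

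If $T_s\cap T_r$ is nonabelian, then $s$ and $r$ have the same elliptic elements, so $r\in\{s,\bar s\}$. Finally $T_s\cap T_{\bar s}=1$.
\end{proof}

\begin{Lemma}\label{lem:compat}
Let $s,r\in\cS$. If a nonabelian subgroup $C\le T_s$ fixes $r$, then $s$ and $r$ are compatible.
\end{Lemma}

\begin{proof}
Let $A=A_s$ and let $V$ be the tree of $r$. If $A$ is elliptic in $V$, then $r\in\{s,\bar s\}$. Otherwise let $V_A$ be its minimal subtree. Lift $C$ to a group $\tilde C$ of automorphisms that fix $A$ pointwise. By Lemma~\ref{lem:fixed} the fixed subgroup of $\tilde C$ is elliptic in $s$, so it equals $A$. The action of $\tilde C$ on $V$ commutes with the irreducible action of $A$, so it is trivial on $V_A$.

If $e$ and $ge$ are both edges of $V_A$, then $\tilde C$ fixes both, hence fixes $g$, and so $g\in A$. Thus $A$ has a single orbit of edges in $V_A$. Let $[p,yp]$ be an edge of $V_A$ and let $A_r$ be the stabiliser of $p$. Then $F_N=A_r*\gen y$. Put $A'=A\cap A_r$.

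Suppose that $yp\in Ap$. We may take $y\in A$, so that $A=A'*\gen y$. The group $A'$ is a free factor of $A_r$ of corank one, say $A_r=A'*\gen z$. The rose with two petals given by $F_N=A'*\gen y*\gen z$ refines both spheres.

Suppose that $yp\notin Ap$. Then $A=A'*yA''y^{-1}$, where $A''=A_r\cap y^{-1}Ay$. For the action of $A_r$ on the tree of $s$, the groups $A'$ and $A''$ stabilise vertices in distinct orbits, because $y\notin AA_r$. Their ranks add up to $N-1$, so $A_r=A'*gA''g^{-1}$ for some $g\in A_r$. Replacing $y$ by $yg^{-1}$, we may assume that $g=1$. The splitting whose quotient is a circle with two vertex groups $A'$ and $A''$, and with stable letter $y$, refines both spheres.
\end{proof}

We will need one dimension bound. Let $G_0\le G$ be the kernel of the action on $H_1(F_N,\Z/3\Z)$. It is torsion-free and has finite index.

\begin{Lemma}\label{lem:dim}
Let $A$ be a free factor of $F_N$ of rank $a\ge2$. Let $P\le G_0$ consist of the elements with a representative that fixes $A$ pointwise. Then $P$ acts freely on a contractible simplicial complex of dimension at most $2(N-a)$.
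\end{Lemma}

\begin{proof}
If $a=N$ then $P$ is trivial, and if $a=N-1$ then $P\le A\times A$. Assume $N-a\ge2$. By the Eilenberg--Ganea theorem, it suffices to bound the cohomological dimension of $P$.

The group $P$ acts on the spine of the Outer space of $F_N$ relative to $A$, which is contractible \cite{GL}. A simplex is a chain of collapses of a free splitting $S$ whose quotient graph has one vertex labelled $A$, all other vertices having trivial group and valence at least $3$. Let $d$ be the valence of the first vertex and $n$ the number of other vertices. The graph has first Betti number $N-a$, so $d+3n\le2n+2(N-a)$. The simplex has dimension at most $n$. Its stabiliser in $P$ is torsion-free and virtually embeds in the group of twists $A^d$, so it has cohomological dimension at most $d$. As $n+d\le2(N-a)$, the bound follows from \cite[Chapter~VIII]{Bro}.
\end{proof}

\subsection{Product roses and pants triples}

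Let $\bx$ be a basis of $F_N$. A \emph{letter} is an element of $\bx$ or the inverse of one. Each letter $x$ is a direction of the rose with $N$ petals defined by $\bx$, and we denote its sphere by $s(\bx,x)$. For letters $x$ and $y\ne x^{\pm1}$, let $\bx^{x,y}$ be the basis obtained by the Nielsen move that replaces $y$ with $yx^{-1}$. This move changes only the spheres of $x^{\pm1}$. We call
$$(s,t,r)=\big(s(\bx,x),\,s(\bx,y),\,s(\bx^{x,y},x)\big)$$
a \emph{pants triple}. These three spheres are the edges of a theta graph. One of its vertices has trivial group; the edges $s$ and $t$ end there and $r$ starts there. Counting crossings with sign attaches to each sphere a primitive class $[s]\in\mathrm{Hom}(F_N,\Z)$. The petals of a rose have independent classes, and $[r]=[s]+[t]$ in a pants triple.

A \emph{product rose} is a rose with $N-2$ petals. Let $\cT(R)$ be the set of the $2N-4$ twist groups of a product rose $R$, and let $\cT$ be the union of all the $\cT(R)$. It is a single conjugacy class of subgroups of $G$, each isomorphic to $F_2$. We write $G_T$ for the normaliser of $T\in\cT$. By Lemma~\ref{lem:fixed}, there is a unique sphere $s(T)$ with $T\le T_{s(T)}$. Two rank-two free factors of a free group coincide if their intersection is nonabelian. Hence \emph{distinct members of $\cT$ have cyclic intersection}.

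Let $R$ be a product rose with vertex group $B$, and let $h,h'$ be directions on distinct petals. Let $x,y$ be the corresponding letters in a basis $\bx$ adapted to $R$. The group
$$T''=\{x\mapsto xb,\ y\mapsto yb\ :\ b\in B\}$$
is called a \emph{diagonal} of $T_{R,h}\times T_{R,h'}$. It is a twist group of the product rose $R''$ with vertex group $B$ defined by $\bx^{x,y}$. The spheres $(s_h,s_{h'},s(T''))$ form a pants triple. Note that $\cT(R'')$ also contains $T_{R,\bar h'}=\{y\mapsto by\}$.

\begin{Lemma}\label{lem:diag}
Let $k\ne k'$ be directions of a product rose $R$ and let $r\in\cS$. Suppose that a subgroup $C\le T_r\cap(T_{R,k}\times T_{R,k'})$ has nonabelian projections to both factors. Then $k'\ne\bar k$, and $(s_k,s_{k'},r)$ is a pants triple.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:fixed}, the $C$-invariant conjugacy classes are those elliptic in $r$. If $k'=\bar k$, they include all those elliptic in $s_k$. Then $r\in\{s_k,s_{k'}\}$, and one projection of $C$ is trivial. So $k'\ne\bar k$.

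The image of $A_r$ in homology has rank $N-1$. Hence the axis in $R$ of some element of $A_r$ crosses the petal of $k$ or that of $k'$, and has a turn involving $k$ or $k'$. Both projections of $C$ are nonabelian, so by Lemma~\ref{lem:turn} this turn is of the form $(k,b,k')$, and $a_k=ba_{k'}b^{-1}$ throughout $C$. After a change of adapted basis, $b=1$. Then $C$ lies in a diagonal $T''$, and $r=s(T'')$ by Lemma~\ref{lem:fixed}.
\end{proof}

\begin{Prop}\label{prop:comb}
Let $f:\cS\to\cS$ commute with $s\mapsto\bar s$ and send pants triples to pants triples. Then $f$ is induced by a unique element of $G$.
\end{Prop}

\begin{proof}
For a basis $\bx$, let $L$ be the endomorphism of $\mathrm{Hom}(F_N,\Z)$ that sends $[s(\bx,x)]$ to $[f(s(\bx,x))]$ for every letter $x$. It is unchanged by Nielsen moves, inversions and permutations of $\bx$. So it is independent of $\bx$, and $[f(s)]=L[s]$ for all $s$. Thus $L$ sends primitive vectors to primitive vectors. It is then injective modulo every prime, hence invertible.

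Two distinct petals of a rose belong to a pants triple, so their images under $f$ are compatible. The spheres $f(s(\bx,x_i))$ are therefore the edges of a splitting with $N$ edges. Their classes are independent, so this splitting is a rose. It defines an ordered basis $\by=f(\bx)$, unique up to conjugation. We label its letters as those of $\bx$.

Let $r=s(\bx^{x,y},x)$. The sphere $f(r)$ is compatible with all petals of $\by$, and its class shows that it is none of them. So it is the new edge in a blow-up of that rose. Collapsing all edges but $s(\by,x)$, $s(\by,y)$ and $f(r)$ gives the theta graph of a pants triple. The collapsed edges are loops, so none of them meets the vertex whose group stays trivial. The blow-up therefore separates the terminal ends of $x$ and $y$ from all other ends. This says that $f(r)=s(\by^{x,y},x)$.

So $\bx\mapsto f(\bx)$ commutes with Nielsen moves, inversions and permutations. These act transitively on the conjugacy classes of ordered bases. The action of $G$ on that set is simply transitive and commutes with them. Hence $f(\bx)=g\bx$ for a unique $g\in G$, and $f(s)=gs$ for all $s$.
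\end{proof}

\section{Measurable embeddings and cocycles}\label{sec:coc}

\subsection{Proper cocycles}

All groups are countable and all maps are measurable. We neglect null sets. A \emph{$K$-space} is a standard Borel space $X$ with an action of $K$ that preserves a nonzero finite measure. A \emph{cocycle} is a map $c:K\times X\to E$ to a group $E$ with $c(kk',x)=c(k,k'x)c(k',x)$. It is \emph{proper} if the action $k(x,e)=(kx,c(k,x)e)$ on $X\times E$ is free and has a measurable fundamental domain.

Let $\Omega$ be a measurable embedding coupling of $H$ into $\Gamma$, and let $X$ be a fundamental domain for $\Gamma$. Then $X\simeq\Gamma\backslash\Omega$ is an $H$-space. Let $c(h,x)\in\Gamma$ be the element that brings the translate of $x$ by $h$ back to $X$. This is a proper cocycle, since $(x,\gamma)\mapsto\gamma^{-1}x$ identifies the $H$-actions on $X\times\Gamma$ and on $\Omega$. It stays proper if $\Gamma$ is replaced by an overgroup.

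Let $E$ act on a Borel space $Z$. A map $f:X\to Z$ is \emph{equivariant} if $f(kx)=c(k,x)f(x)$. For $u:X\to E$, the cocycle $u(kx)^{-1}c(k,x)u(x)$ is \emph{cohomologous} to $c$. When we replace $c$ by it, we replace $f$ by $u^{-1}f$. An \emph{extension} of $X$ is a $K$-space with a $K$-map to $X$ under which null sets have null preimages. This map need not be onto: invariant subsets of positive measure are extensions.

We say that something holds \emph{after extension} if it holds once $c$ is pulled back to some extension and replaced by a cohomologous cocycle. These operations preserve properness, as does restriction to a subgroup of $K$. Let $\Fin(Z)$ be the set of nonempty finite subsets of $Z$. We use the following facts freely.
\begin{itemize}
\item An equivariant map $\sigma:X\to\Fin(Z)$ gives an equivariant map to $Z$ on the extension $\{(x,z):z\in\sigma(x)\}$.
\item After extension, an equivariant map to a countable set is constant, and $c$ takes values in the stabiliser of that constant. We then take this stabiliser as the new target group.
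\item In particular, after extension $c$ takes values in a finite-index subgroup as deep as we wish.
\end{itemize}

\subsection{Amenability and width}

\begin{Def}
Let $L\le K$ and let $Y\subseteq X$ be $L$-invariant. We say that $L$ is \emph{amenable in $E$} over $Y$ if there are maps $\xi_n:Y\to\Prob(E)$ such that for every $k\in L$,
$$\int_Y\|\xi_n(kx)-c(k,x)\xi_n(x)\|_1\,dx\longrightarrow0.$$
By exhaustion there is a largest such $Y$, denoted $\Am(L,E)$. If it is null, $L$ is \emph{nowhere amenable in $E$}. Given a homomorphism $E\to Q$, the same terms with $Q$ in place of $E$ refer to the composed cocycle.
\end{Def}

The set $\Am(L,E)$ is invariant under the normaliser of $L$. It does not change if $c$ is replaced by a cohomologous cocycle, or if $E$ is replaced by an overgroup $E'$ (use an $E$-equivariant map $E'\to E$). For an extension, the corresponding set is the preimage of $\Am(L,E)$, as one sees by averaging $\xi_n$ over fibres. Taking images and products of measures gives
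$$\Am(L,E)\subseteq\Am(L,Q),\qquad\Am(L,Q_1\times Q_2)=\Am(L,Q_1)\cap\Am(L,Q_2).$$

A group $P$ \emph{acts amenably} on a standard Borel space $Z$ if the action is amenable for every quasi-invariant probability measure. Equivalently \cite{ADR}, for every such measure there are maps $\eta_m:Z\to\Prob(P)$ such that $\|\eta_m(pz)-p\eta_m(z)\|_1\to0$ in measure for all $p\in P$. The next lemma is the usual argument for extensions of amenable actions.

\begin{Lemma}\label{lem:ext}
Let $E$ act on $Z$, let $P$ be a normal subgroup acting amenably, and let $f:X\to Z$ be $L$-equivariant. Then $\Am(L,E)=\Am(L,E/P)$. In particular this equality holds whenever $P$ is amenable.
\end{Lemma}

\begin{proof}
Let $Q=E/P$, let $\sigma:Q\to E$ be a section, and let $\xi_n$ witness amenability in $Q$. Choose $\eta_m$ for a measure on $Z$ that dominates all $E$-translates of the law of $f$. Put
$$\zeta_{n,m}(x)=\sum_{q\in Q}\xi_n(x)(q)\;\sigma(q)\,\eta_m\big(\sigma(q)^{-1}f(x)\big).$$
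Let $e=c(k,x)$ have image $\bar e$ in $Q$. Then $e\sigma(q)=\sigma(\bar eq)p$ with $p\in P$. So, as $m\to\infty$, the measure $e\sigma(q)\eta_m(\sigma(q)^{-1}f(x))$ is asymptotic to $\sigma(\bar eq)\eta_m(\sigma(\bar eq)^{-1}f(kx))$. By dominated convergence,
$$\limsup_m\int\|\zeta_{n,m}(kx)-e\,\zeta_{n,m}(x)\|_1\,dx\le\int\|\xi_n(kx)-\bar e\,\xi_n(x)\|_1\,dx.$$
A diagonal sequence witnesses amenability in $E$.
\end{proof}

For the rest of this section and in the next one, $K=\prod_{i\in I}K_i$ is a finite direct product. We write $K_J$ for the product over $J\subseteq I$, and $K_{\ne i}$ for $K_{I\setminus\{i\}}$.

\begin{Def}
The \emph{width} of $c:K\times X\to E$ is the $K$-invariant function
$$\wid_E(x)=\min\{\#J\ :\ x\in\Am(K_{I\setminus J},E)\}.$$
\end{Def}

The width pulls back to extensions. Passing from $K$ to $K_{\ne i}$ lowers it by at most one. If $E\to Q_1\times Q_2$ has amenable kernel, then $\wid_E\le\wid_{Q_1}+\wid_{Q_2}$. To prove that a bound on the width holds almost everywhere, we may restrict to the invariant set where it fails and seek a contradiction there. So we may always pass to extensions in such proofs.

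\subsection{An obstruction from $\ell^2$-Betti numbers}

We use the following results of Gaboriau \cite[Sections~3 and~5]{Gab} on measure-preserving equivalence relations on a probability space. The orbit relation of a free action has the same $\ell^2$-Betti numbers as the acting group. If a relation acts freely, with a fundamental domain, on a field of contractible simplicial complexes of dimension $p$, then its $\ell^2$-Betti numbers vanish above degree $p$. This vanishing passes to increasing unions.

\begin{Prop}\label{prop:l2}
Assume that every $K_i$ contains $F_2$ and that $c:K\times X\to E$ is proper. Let $P$ be a normal subgroup of $E$ that acts freely on a contractible simplicial complex of dimension $p$. Then $\wid_{E/P}\ge\#I-p$. In particular, each $K_i$ is nowhere amenable in $E$.
\end{Prop}

\begin{proof}
Let $Q=E/P$ and let $\bar c$ be the image of $c$. After restricting, we may assume that $K=F_2^d$ is amenable in $Q$ over $X$, as witnessed by $\xi_n$. We must show that $d\le p$.

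We turn the measures $\xi_n$ into points by a standard coupling. Let $t=(t_q)_{q\in Q}$ be independent exponential variables of mean one. For $\xi\in\Prob(Q)$, let $u(\xi,t)$ be the point $q$ that minimises $t_q/\xi(q)$. The probability that $u(\xi,t)=u(\xi',t)=q$ is
$$\Big(\sum_{q'}\max\Big(\frac{\xi(q')}{\xi(q)},\frac{\xi'(q')}{\xi'(q)}\Big)\Big)^{-1}\ \ge\ \frac{\min(\xi(q),\xi'(q))}{\|\max(\xi,\xi')\|_1}.$$
Summing over $q$ shows that $u(\xi,t)\ne u(\xi',t)$ with probability at most $\|\xi-\xi'\|_1$.

Let $K$ act on $Y=X\times\mathbb R_+^Q\times\{0,1\}^K$ by $k(x,t,z)=(kx,\bar c(k,x)t,kz)$. This action is free and measure-preserving. Let $\cR$ be its orbit relation, and put $u_n(x,t,z)=u(\xi_n(x),t)$. Then
$$\cR_n=\{(y,ky)\ :\ u_n(ky)=\bar c(k,y)u_n(y)\}$$
is a subrelation of $\cR$. For each generator $k$, the measure of the set of $y$ with $(y,ky)\notin\cR_n$ tends to $0$. Pass to a subsequence along which these measures are summable. By the Borel--Cantelli lemma, $\cR$ is the increasing union of the relations $\cR'_m=\bigcap_{n\ge m}\cR_n$.

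Lifting $u_m$ to $E$ shows that on $\cR'_m$ the cocycle $c$ is cohomologous to a cocycle with values in $P$. Since $c$ is proper, $\cR'_m$ acts freely on $Y\times P$ with a fundamental domain. It therefore does so on the constant field whose fibre is the given $P$-complex. Thus the $\ell^2$-Betti numbers of $\cR$ vanish above degree $p$. The $d$-th $\ell^2$-Betti number of $F_2^d$ is $1$, so $d\le p$.
\end{proof}

\section{Cocycles from direct products towards $\Out(F_N)$}\label{sec:prod}

\subsection{Boundary maps, after Monod--Shalom and Guirardel--Horbez--L\'ecureux}

We use the framework of \cite{GHL}, keeping its amenability axiom separate. A \emph{boundary triple} for $E$ consists of a countable $E$-set $\DD$, a compact metrisable $E$-space $\KK$ and a standard Borel $E$-space $\Delta$. It comes with an invariant Borel partition $\KK=\KK_0\sqcup\KK_\infty$ and equivariant Borel maps
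$$\KK_0\to\Fin(\DD),\qquad\KK_\infty\to\Delta,\qquad\Delta^{(3)}\to\Fin(\DD),$$
where $\Delta^{(3)}$ is the set of triples of distinct points. The last map is the \emph{barycentre}.

\begin{Ex}[Trees]\label{ex:tree}
Let $E$ act on a countable tree $S$. Take for $\DD$ the set of vertices, for $\Delta$ the set $\partial S$ of ends, and $\KK=\DD\sqcup\Delta$ with the topology generated by half-trees. The barycentre is the median. A subgroup that acts freely on edges acts amenably on $\partial S$: average over the first $m$ edges of the ray from a base vertex.
\end{Ex}

\begin{Ex}[The five-punctured sphere]\label{ex:mcg}
Let $E$ be a torsion-free finite-index subgroup of the mapping class group of the five-punctured sphere. Take for $\DD$ the set of curves, for $\KK$ the space of projective measured laminations, and for $\Delta$ the boundary of the curve graph \cite{Kla,GHL}. The action on $\Delta$ is amenable \cite{Kid08,Ham}. By acylindricity \cite{Bow}, every point of $\Delta^{(3)}$ has a neighbourhood that meets only finitely many of its translates. As $E$ is torsion-free, it acts freely on $\Delta^{(3)}$ with a Borel fundamental domain. So there is an equivariant Borel map $\Delta^{(3)}\to E$.
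\end{Ex}

\begin{Ex}[Relative Outer spaces]\label{ex:out}
Let $A$ be a free group of rank at least $3$, and let $\cF=\{[A_1],\dots,[A_\ell]\}$ be a proper free factor system, possibly empty. Assume that $\cF$ is \emph{nonsporadic}, i.e.\ not the system of vertex groups of a one-edge free splitting. Let $E\le\Out(A)$ be the group preserving each $[A_j]$. Take for $\KK$ the compactified relative Outer space, and for $\KK_\infty$ its arational trees. Take for $\Delta$ the boundary of the relative free factor graph, and for $\DD$ the set of proper free factor systems strictly larger than $\cF$.

A relative free splitting, or a proper nonperipheral relative free factor, canonically determines a finite subset of $\DD$. Hence the three maps are provided by \cite{Rey,Hor}, \cite{GHb} and \cite[Theorem~3]{GHL} respectively. Moreover, \emph{the kernel of $E\to\prod_j\Out(A_j)$ acts amenably on $\Delta$}, by \cite[Theorem~6.4]{BGH} and \cite[Proposition~7.2]{GHL}.
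\end{Ex}

The following alternative is proved by the method of Monod and Shalom \cite{MS}. The cocycle need not be proper.

\begin{Prop}\label{prop:tri}
Let $c:K\times X\to E$ be a cocycle and let $(\DD,\KK,\Delta)$ be a boundary triple for $E$. After extension, one of the following holds.
\begin{enumerate}[(1)]
\item There is a $K$-equivariant map $X\to\DD$.
\item There is a $K$-equivariant map $X\to\Delta$.
\item For some $i\in I$, there is a $K_{\ne i}$-equivariant map $X\to\Delta^{(3)}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\BB_i$ be the Poisson boundary of a lazy symmetric generating measure on $K_i$, and let $\BB=\prod_i\BB_i$. The action of $K$ on $\BB$ is amenable \cite{Zim}. Every equivariant map from $\BB\times\BB$ to a separable Banach space with an isometric $K$-action is constant \cite{Kai}. We apply this to $L^1(X)$ and to $L^1(X,\ell^1(\Fin(\DD)))$. It shows that bounded invariant functions on $X\times\BB\times\BB$, and bounded equivariant maps from this space to $\ell^1(\Fin(\DD))$, depend only on $x\in X$.

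Assume that (1) holds on no extension. Then every such map to $\ell^1(\Fin(\DD))$ is zero, since otherwise its largest entries would give (1). Using the barycentre, we deduce:
\begin{itemize}
\item[$(*)$] every equivariant map $X\times\BB\times\BB\to\Prob(\Delta)$ takes values in measures supported on at most two points.
\end{itemize}

By amenability there is an equivariant map $X\times\BB\to\Prob(\KK)$. These measures give no mass to $\KK_0$, so we can push them to $\Delta$. Let $\sigma(x,b)$ be the support of the resulting measure. By $(*)$, the set $\sigma(x,b)\cup\sigma(x,b')$ has at most two points. The cardinality of $\sigma(x,b)$, and whether $\sigma(x,b)=\sigma(x,b')$, depend only on $x$. If this equality holds on a set of positive measure, we obtain (2). Otherwise $\sigma(x,b)$ is a single point $\phi(x,b)$, and $\phi(x,b)\ne\phi(x,b')$ almost everywhere.

Let $b^i$ be obtained from $b$ by replacing $b_i$ with $b'_i$. Whether $\phi(x,b)=\phi(x,b^i)$ depends only on $x$, and after extension not even on $x$. This equality fails for at least one $i$. Suppose that it fails for two indices $i\ne j$. Then $\phi(x,b^i)=\phi(x,b^j)$ by $(*)$. But $b^i$ and $b^j$ are independent, given the coordinates outside $\{i,j\}$. So $\phi$ does not depend on $(b_i,b_j)$, a contradiction.

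Hence $\phi$ is a function of $(x,b_i)$ for a single $i$. The group $K_{\ne i}$ acts trivially on $\BB_i$, so evaluating $\phi$ at three generic points of $\BB_i$ gives (3).
\end{proof}

\subsection{Cocycles to triangular subgroups}

\begin{Lemma}\label{lem:two}
\begin{enumerate}[(a)]
\item Every cocycle to $\Out(F_2)$ or $\Aut(F_2)$ has width at most $1$.
\item Consider a cocycle from $K=K_1\times K_2$ to $\Aut(F_2)$, and a subgroup $L\le K$ that projects onto $K_1$. If $K_1$ is nowhere amenable in $\Aut(F_2)$, then so is $L$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We claim that after extension, and after dividing the target by an amenable normal subgroup, either $K$ is amenable in the target or the cocycle is trivial on some $K_{\ne i}$. Point (a) follows from this claim.

For a free target, apply Proposition~\ref{prop:tri} to a Cayley tree. In cases (1) and (2), $K$ is amenable in the target, by Lemma~\ref{lem:ext}. In case (3), the median gives a $K_{\ne i}$-equivariant map to the target group, which trivialises the cocycle on $K_{\ne i}$. The claim follows for virtually free targets, such as $\Out(F_2)$, and for their extensions with cyclic kernel.

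The group $\Aut(F_2)$ is commensurable with the mapping class group of the five-punctured sphere \cite{DFG}, so we may use Example~\ref{ex:mcg}. In case (1) we reduce to the stabiliser of a curve, which is an extension of a virtually free group with cyclic kernel. Cases (2) and (3) are treated as for free groups.

For (b), suppose that $L$ is amenable in $\Aut(F_2)$ over a set $Y$ of positive measure. Replace $X$ by $KY$, so that $Y$ has nonnull preimage in every extension. By the claim we may assume that $c$ is trivial on $K_2$. Then $c((k_1,k_2),x)=c(k_1,x)$ is a $K_2$-invariant function of $x$. Let $\xi_n$ witness amenability over $Y$, and extend it by zero. Let $\mathbb E$ be the conditional expectation onto $K_2$-invariant functions. The maps $\mathbb E\xi_n$ are asymptotically $K_1$-equivariant. Their total mass is $\mathbb E1_Y$, which is $K$-invariant and nonzero. After normalising, they show that $K_1$ is amenable in the target over a set of positive measure, a contradiction.
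\end{proof}

\begin{Def}
We define \emph{triangular} subgroups $E\le\Out(F_n)$ by induction on $n$. For $n\le2$, every subgroup is triangular. For $n\ge3$, we require that $E$ preserve a one-edge free splitting $S$, act trivially on its quotient graph, and have triangular image in $\Out(A)$ for each vertex group $A$ of $S$.

For $m\ge1$, let $E^{(m)}\le\Aut(F_n)^m$ be the group of $m$-tuples with a common outer class in $E$. Put $E^{(0)}=E$.
\end{Def}

\begin{Prop}\label{prop:width}
Let $E\le\Out(F_n)$ be triangular, with $n\ge2$. Every cocycle to $E^{(m)}$ satisfies:
\begin{enumerate}[(a)]
\item $\wid_{E^{(m)}}\le\wid_E+m$;
\item $\wid_{E^{(m)}}\le2n-4+m$, unless $(n,m)=(2,0)$;
\item $\wid_E\le2n-5$, if $n\ge3$ and the splitting $S$ is separating.
\end{enumerate}
\end{Prop}

\begin{proof}
For $n=2$, use Lemma~\ref{lem:two} in each coordinate. Let $n\ge3$ and argue by induction. Cyclic vertex groups have finite automorphism groups, so they contribute nothing to the widths below.

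(a) After deleting $\wid_E$ factors, we may assume that $K$ is amenable in $E$. It then suffices to show that each coordinate has width at most $1$, so let $m=1$. The group $E^{(1)}$ acts on the tree $S$, and its normal subgroup $F_n$ acts amenably on $\partial S$. Apply Proposition~\ref{prop:tri}. In cases (2) and (3), Lemma~\ref{lem:ext} shows that $K$, or some $K_{\ne i}$, is amenable in $E^{(1)}$.

In case (1), the cocycle takes values in the stabiliser in $E^{(1)}$ of a vertex of $S$. Let $A\le F_n$ be the group of this vertex. The natural map from the stabiliser to $E\times\Aut(A)$ has the centre of $A$ as its kernel. The image in $\Out(A)$ is triangular, and $K$ is amenable in it. By induction the width in $\Aut(A)$ is at most $1$, as required.

(b), (c) If $S$ is nonseparating, then $E$ embeds in $E_1^{(2)}$ for a triangular $E_1\le\Out(F_{n-1})$. So $\wid_E\le2(n-1)-4+2=2n-4$. If $S$ is separating, with vertex groups of ranks $a+a'=n$, then $E$ embeds in $\Aut(F_a)\times\Aut(F_{a'})$, with triangular outer images. So
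$$\wid_E\le\max(2a-3,0)+\max(2a'-3,0)\le2n-5.$$
We conclude by (a).
\end{proof}

\subsection{Maximal products preserve roses}

In this subsection, \emph{every $K_i$ contains $F_2$, $\#I\ge2N-4$, and $c:K\times X\to G$ is proper}. By Proposition~\ref{prop:l2}, $\wid_G=\#I$.

\begin{Prop}\label{prop:triangular}
Suppose that $c$ takes values in the stabiliser of the conjugacy class of a free factor $A\le F_N$. After extension, the image of $c$ in $\Out(A)$ takes values in a triangular subgroup. In particular, $\#I=2N-4$.
\end{Prop}

\begin{proof}
We argue by induction on the rank $a$ of $A$, and may assume that $a\ge3$. Chains of free factor systems have bounded length. So after extension, $c$ preserves a proper free factor system $\cF=\{[A_1],\dots,[A_\ell]\}$ of $A$, and no further extension has an equivariant map to the set of strictly larger proper systems. After further extensions, $c$ takes values in $G_0$ and preserves each $[A_j]$. By induction we may also assume that it has triangular image in each $\Out(A_j)$.

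If $\cF$ is sporadic, the associated one-edge splitting is invariant, and we are done. Suppose that it is not. Proposition~\ref{prop:l2} and Lemma~\ref{lem:dim} give
\begin{equation}\label{eq:lower}
\wid_{\Out(A)}\ \ge\ 2N-4-2(N-a)\ =\ 2a-4.
\end{equation}
Now apply Proposition~\ref{prop:tri} to Example~\ref{ex:out}. Case (1) is excluded by the choice of $\cF$. So $K$, or some $K_{\ne i}$, has an equivariant map to $\Delta$. Let $a_j$ be the rank of $A_j$. Lemma~\ref{lem:ext}, Lemma~\ref{lem:two} and Proposition~\ref{prop:width} give
\begin{equation}\label{eq:upper}
\wid_{\Out(A)}\ \le\ 1+\sum_{j\,:\,a_j\ge2}(2a_j-3).
\end{equation}
The sum is at most $2a-6$. This is clear if it is empty or has at least two terms. If it has a single term, then $a_j\le a-2$ because $\cF$ is nonsporadic. So \eqref{eq:upper} contradicts \eqref{eq:lower}.

For the last assertion, take $A=F_N$ and use Proposition~\ref{prop:width}(b).
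\end{proof}

\begin{Prop}\label{prop:rose}
Suppose that $c$ takes values in $G_U$, for a rose $U$ with at most $N-2$ petals. After extension, $c$ takes values in $G_R$ for a product rose $R$ that refines $U$. Moreover, there is a bijection $h\mapsto i(h)$ from the directions of $R$ to $I$ such that, in the coordinate $\theta_h$, the group $K_{\ne i(h)}$ is amenable and $K_{i(h)}$ is nowhere amenable.
\end{Prop}

\begin{proof}
Let $A$ be the vertex group of $U$, of rank $n$, and let $m=2(N-n)$ be the number of directions. The width of $c$ is $2N-4=2n-4+m$. We show that if $n\ge3$, a petal can be added to $U$.

By Proposition~\ref{prop:triangular}, we may assume that $c$ takes values in $E^{(m)}\le G_U$ for a triangular $E\le\Out(A)$. Let $S$ be the splitting of $A$ preserved by $E$. It is nonseparating, by Proposition~\ref{prop:width}(a) and~(c).

Fix a direction $h$ of $U$. Apply Proposition~\ref{prop:tri} to the action on the tree $S$ given by $\theta_h$. We exclude cases (2) and (3). If a subproduct of $K$ has an equivariant map to $\partial S$, then by Lemma~\ref{lem:ext} the coordinate $\theta_h$ does not add to its width. For this subproduct, Proposition~\ref{prop:width}(a) applied to the other coordinates gives
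\begin{equation}\label{eq:drop}
\wid_{E^{(m)}}\le\wid_E+m-1.
\end{equation}
In case (2), this bounds the width of $c$ by $2n-5+m$, a contradiction.

In case (3), restrict to $K_{\ne i}$. Three distinct ends determine three edges of $S$ ending at a common vertex. Let $A'\le A$ be the group of that vertex. As $S$ has only two directions, two of these edges are of the form $e$ and $be$, with $1\ne b\in A'$. After extension, $\theta_h\circ c$ fixes $e$ and $be$, so it fixes $b$. Now $E$ embeds in $\Aut(A')^2$ by the two coordinates of $S$. On the range of the cocycle, the coordinate attached to $e$ fixes $b$. So the kernel of the other coordinate embeds in the centraliser of $b$, which is cyclic. By Proposition~\ref{prop:width}(b), the width of $K_{\ne i}$ in $E$ is thus at most $2(n-1)-3$. By \eqref{eq:drop}, the width of $c$ is at most $1+(2n-5)+(m-1)$, again a contradiction.

So, after extension, $\theta_h\circ c$ fixes a vertex $p_h$ of $S$. Do this for each $h$ in turn. Blow up the vertex of $U$ into $S$, attaching the edge $e_h$ at $p_h$. The result is an invariant rose with one more petal.

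By iteration we reach a product rose $R$, and $G_R\le\Aut(F_2)^{2N-4}$. By Lemma~\ref{lem:two}, after extension there is for each $h$ an index $i(h)$ such that $K_{\ne i(h)}$ is amenable in the coordinate $\theta_h$. No $K_i$ can be amenable in all coordinates over a set of positive measure. So $h\mapsto i(h)$ is onto, hence bijective, and $K_{i(h)}$ is nowhere amenable in $\theta_h$.
\end{proof}

\section{Rigidity of measurable embeddings into $\Out(F_N)$}\label{sec:rig}

\begin{Setting}\label{setting}
Let $N\ge4$. Let $M$ be the normal closure in $G$ of some $\tau_w$ with $w\ne1$, and let $M\le H\le G$. Let $c:H\times X\to G$ be a proper cocycle. For $T\in\cT$ put $K_T=M\cap T$. For a product rose $R$ put $D_R=\prod_{T\in\cT(R)}K_T\le H$.
\end{Setting}

The members of $\cT$ are conjugate, and every automorphism of $T$ is induced by an element of $G_T$. So $K_T$ is a nontrivial characteristic subgroup of $T$, hence a nonabelian free group. Any isomorphism $T\to T'$ sends $K_T$ to $K_{T'}$. In particular, if $T''$ is a diagonal of $T\times T'$, then $K_{T''}$ lies in $K_T\times K_{T'}$ and projects onto both factors.

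\paragraph{Structure of the proof.} Section~\ref{sec:tw} associates to almost every $x$ a map $\Psi_x:\cT\to\cT$. Section~\ref{sec:sph} shows that it induces a map on spheres that preserves pants triples. Section~\ref{sec:end} deduces that $c$ is cohomologous to the inclusion of $H$ in $G$.

\subsection{Twist groups through a measurable embedding}\label{sec:tw}

Let $T\in\cT$ and let $\psi:X\to\cT$ be $K_T$-equivariant. Since $\cT$ is a single orbit, we can make $\psi$ a constant $T^*$ by passing to a cohomologous cocycle. Then $c|_{K_T}$ takes values in $G_{T^*}$. We call $\psi$ a \emph{twist map} for $K_T$ if $K_T$ is amenable in $G_{T^*}/T^*$. This does not depend on the choices. The definition makes sense on any extension of the $K_T$-space $X$.

\begin{Lemma}\label{lem:unique}
On any such extension, the following hold.
\begin{enumerate}[(a)]
\item If a twist map is constant equal to $T^*$, and $c|_{K_T}$ takes values in $E\le G_{T^*}$, then $E\cap T^*$ is nonabelian.
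\item The group $K_T$ has at most one twist map.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:l2}, $K_T$ is nowhere amenable in $G$. It is amenable in $E/(E\cap T^*)$, so (a) follows from Lemma~\ref{lem:ext}.

If two twist maps differ, then after extension they are constants $T_1\ne T_2$, and $c|_{K_T}$ takes values in $E=G_{T_1}\cap G_{T_2}$. Then $K_T$ is amenable in $E/(T_1\cap T_2)$. As $T_1\cap T_2$ is cyclic, this contradicts Lemma~\ref{lem:ext}.
\end{proof}

\begin{Prop}\label{prop:psi}
Every $K_T$ has a twist map $x\mapsto\Psi_x(T)$ defined on $X$. For almost every $x$, the following hold.
\begin{enumerate}[(i)]
\item For all $h\in H$ and $T\in\cT$, we have $\Psi_{hx}(hTh^{-1})=c(h,x)\Psi_x(T)c(h,x)^{-1}$.
\item For every product rose $R$, there is a product rose $\Psi_x(R)$ such that $\Psi_x$ restricts to a bijection $\cT(R)\to\cT(\Psi_x(R))$.
\end{enumerate}
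Moreover:
\begin{enumerate}[(i),resume]
\item If $x\mapsto\cU_x$ is a $D_R$-equivariant map to finite sets of unoriented spheres, then $\cU_x$ consists of petals of $\Psi_x(R)$ for almost every $x$.
\end{enumerate}
\end{Prop}

\begin{proof}
Fix $R$ and a $D_R$-invariant subset of positive measure. Apply Proposition~\ref{prop:rose} to $D_R$ over this subset, starting with the rose with no petals. We get an extension $X'$ and an invariant product rose $R'$. The factor of index $i(h)$ is amenable in all coordinates but $\theta_h$, hence in $G_{R'}/T_{R',h}$. So the constant $T_{R',h}$ is a twist map for this factor on $X'$.

By Lemma~\ref{lem:unique}(b), its two pullbacks to the fibre product $X'\times_XX'$ agree. It therefore descends to a twist map on the image of $X'$ in $X$. Exhaustion and uniqueness give $\Psi$ on all of $X$, together with (ii).

The translate by $h\in H$ of a twist map for $K_T$ is a twist map for $K_{hTh^{-1}}$. So (i) follows from uniqueness.

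If (iii) fails, consider the pairs $(x,u)$ where $u\in\cU_x$ is not a petal of $\Psi_x(R)$. They form an extension for $D_R$. Apply Proposition~\ref{prop:rose} there, starting with the invariant one-petal rose $u$. We get twist maps coming from a product rose that has $u$ as a petal. By uniqueness this rose is $\Psi_x(R)$, a contradiction.
\end{proof}

\subsection{Spheres through a measurable embedding}\label{sec:sph}

We write $s_x(T)$ for the sphere $s(\Psi_x(T))$.

\begin{Prop}\label{prop:pants}
For almost every $x$ and every product rose $R$, the following hold.
\begin{enumerate}[(i)]
\item If $T,T'\in\cT(R)$ belong to distinct petals and $T''$ is a diagonal of $T\times T'$, then $(s_x(T),s_x(T'),s_x(T''))$ is a pants triple.
\item For every direction $h$ of $R$, the spheres $s_x(T_{R,h})$ and $s_x(T_{R,\bar h})$ are opposite.
\end{enumerate}
\end{Prop}

\begin{proof}
(i) Split $X$ into finitely many $D_R$-invariant sets, and change $c$ within its cohomology class. We may then assume that $c|_{D_R}$ takes values in $G_{R'}$ for a product rose $R'$, and that $\Psi$ is constant on $\cT(R)$. Write $\Psi(T)=T_{R',k}$ and $\Psi(T')=T_{R',k'}$.

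Each factor of $D_R$ is amenable in all coordinates of $R'$ but its own, so it is nowhere amenable in its own. By Lemma~\ref{lem:two}(a), $K_T\times K_{T'}$ is amenable in every coordinate other than $\theta_k$ and $\theta_{k'}$. So is its subgroup $K_{T''}$. By Lemma~\ref{lem:two}(b), $K_{T''}$ is nowhere amenable in $\theta_k$ and nowhere amenable in $\theta_{k'}$.

The set where (i) fails is $K_{T''}$-invariant. Suppose that it has positive measure, and restrict to it. After extension, $\Psi(T'')$ is a constant $T^*$ and $c|_{K_{T''}}$ takes values in $E=G_{R'}\cap G_{T^*}$. Put
$$C=T^*\cap(T_{R',k}\times T_{R',k'}).$$
Since $N\ge4$, there are coordinates other than $\theta_k$ and $\theta_{k'}$, and their common kernel is $T_{R',k}\times T_{R',k'}$. So $K_{T''}$ is amenable in $E/C$. If $\theta_k(C)$ were abelian, Lemma~\ref{lem:ext} would make $K_{T''}$ amenable in $\theta_k(E)$. The same goes for $k'$. So both projections of $C$ are nonabelian. By Lemma~\ref{lem:diag}, $(s_k,s_{k'},s(T^*))$ is a pants triple, a contradiction.

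(ii) The map $\Psi_x$ induces a bijection between the directions of $R$ and those of $\Psi_x(R)$. By (i), directions on distinct petals go to directions on distinct petals. Both roses have $N-2$ petals, so opposite directions go to opposite directions.
\end{proof}

\begin{Prop}\label{prop:sphere}
For almost every $x$, the sphere $s_x(T)$ depends only on $s(T)$.
\end{Prop}

\begin{proof}
Fix $s\in\cS$ and let $\cT_s=\{T\in\cT:s(T)=s\}$. For each $T\in\cT_s$, choose a product rose having $T$ as a twist group, and let $\bar T$ be the twist group of the opposite direction. Then $\bar T\le T_{\bar s}$, and $s_x(\bar T)$ is opposite to $s_x(T)$. Let $\cU_x$ be the set of unoriented spheres underlying the $s_x(T)$, for $T\in\cT_s$.

\medbreak
\textbf{Step 1: $\cU_x$ is finite.} Let $T_1,T_2\in\cT_s$. The group $K_{T_1}\le T_s$ commutes with $\bar T_2$. By Proposition~\ref{prop:psi}(i), $x\mapsto\Psi_x(\bar T_2)$ is $K_{T_1}$-equivariant. Split $X$ according to the $G$-orbit of the pair $(\Psi_x(T_1),\Psi_x(\bar T_2))$ and apply Lemma~\ref{lem:unique}(a). For almost every $x$, we find that
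\begin{equation}\label{eq:nonab}
\Psi_x(T_1)\cap G_{\Psi_x(\bar T_2)}\quad\text{is nonabelian.}
\end{equation}
This subgroup of $T_{s_x(T_1)}$ fixes $s_x(T_2)$. By Lemma~\ref{lem:compat}, the elements of $\cU_x$ are pairwise compatible, so there are finitely many of them.

\medbreak
\textbf{Step 2: $\cU_x$ has one element.} Let $R$ be any product rose having $s$ as a petal. The group $D_R$ fixes $s$, so it permutes $\cT_s$, and $\cU$ is $D_R$-equivariant. By Proposition~\ref{prop:psi}(iii), $\cU_x$ consists of petals of $\Psi_x(R)$, for all such $R$.

Fix one such $R$, and let $T'\in\cT(R)$ satisfy $s(T')=s$. Suppose that $\cU_x$ contains a petal other than that of $s_x(T')$. It is the petal of $s_x(T)$ for some $T\in\cT(R)$ that belongs to a petal of $R$ other than $s$. Let $T''$ be a diagonal of $T\times T'$, and let $R''$ be the associated product rose.

The set $\cT(R'')$ contains $T''$ and the twist group of $R$ opposite to $T'$. So $s_x(T'')$ and $s_x(T')$ are petals of $\Psi_x(R'')$. As $s$ is a petal of $R''$, the sphere $s_x(T)$, which lies in $\cU_x$, is a petal of $\Psi_x(R'')$ too. These three spheres form a pants triple, so they are distinct and have dependent classes. This is impossible for petals of a rose.

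\medbreak
\textbf{Step 3: orientations agree.} Suppose that for some $T_1,T_2\in\cT_s$, the spheres $s_x(T_1)$ and $s_x(T_2)$ are opposite on a set of positive measure. On this set $s_x(T_1)=s_x(\bar T_2)$. So $\Psi_x(T_1)$ and $\Psi_x(\bar T_2)$ are rank-two free factors of the same free group $T_{s_x(T_1)}$. Free factors are malnormal, so \eqref{eq:nonab} forces them to be equal.

Both maps are equivariant under $K_{T_1}\times K_{\bar T_2}$. After extension they equal a constant $T^*$, and the cocycle of this product takes values in $G_{T^*}$. As $T^*$ has trivial centre, the map
$$G_{T^*}\longrightarrow\Aut(T^*)\times G_{T^*}/T^*$$
is injective. Each of the two factors is amenable in $G_{T^*}/T^*$ and nowhere amenable in $G$. So each is nowhere amenable in $\Aut(T^*)\simeq\Aut(F_2)$. This contradicts Lemma~\ref{lem:two}(a).
\end{proof}

\subsection{From spheres to cocycle rigidity}\label{sec:end}

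\begin{Th}\label{thm:cocycle}
In Setting~\ref{setting}, there is a measurable map $\Theta:X\to G$ such that for all $h\in H$ and almost every $x\in X$,
$$c(h,x)=\Theta(hx)\,h\,\Theta(x)^{-1}.$$
\end{Th}

\begin{proof}
By Proposition~\ref{prop:sphere}, the formula $f_x(s(T))=s_x(T)$ defines a map $f_x:\cS\to\cS$ for almost every $x$. Since $N\ge4$, every pants triple has the form $(s(T),s(T'),s(T''))$, where $T''$ is a diagonal of $T\times T'$. By Proposition~\ref{prop:pants}, $f_x$ preserves pants triples and commutes with $s\mapsto\bar s$. By Proposition~\ref{prop:comb}, it is induced by a unique $\Theta(x)\in G$, which depends measurably on $x$. Proposition~\ref{prop:psi}(i) gives $f_{hx}(hs)=c(h,x)f_x(s)$ for all $s$. Hence $\Theta(hx)h=c(h,x)\Theta(x)$.
\end{proof}

\section{Conclusion}\label{sec:concl}

We now return to couplings and prove the statements of the introduction.

\begin{restated}{Theorem~\ref{thm:main}}
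Let $N\ge4$, let $H\le G$ be twist-saturated and let $\Gamma\le G$. Every measurable embedding coupling $\Omega$ of $H$ into $\Gamma$ has a $(\Gamma\times H)$-equivariant map $\Phi:\Omega\to G$. In particular, $H$ measurably embeds into $\Gamma$ if and only if a finite-index subgroup of $H$ is conjugate into $\Gamma$.
\end{restated}

\begin{proof}
Let $X$ be a fundamental domain for $\Gamma$, with its proper cocycle $c:H\times X\to\Gamma\le G$. Take $\Theta$ from Theorem~\ref{thm:cocycle}, and put $\Phi(\gamma x)=\gamma\Theta(x)$. Write $h\cdot x$ for the induced action on $X$. In $\Omega$ we have $hx=c(h,x)^{-1}(h\cdot x)$, so
$$\Phi(hx)=c(h,x)^{-1}\Theta(h\cdot x)=\Theta(x)h^{-1}.$$
Thus $\Phi$ is equivariant.

It pushes the measure on $\Gamma\backslash\Omega$ to a finite $H$-invariant measure on the countable set $\Gamma\backslash G$. So some coset $\Gamma g$ has a finite $H$-orbit, and its stabiliser in $H$ lies in $g^{-1}\Gamma g$. The converse holds because $H$ is measure equivalent to its finite-index subgroups, and measurable embeddings can be composed \cite[Proposition~2.9]{DKLMT}.
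\end{proof}

The next statement contains Theorem~\ref{thm:cohopf}, by taking $H=G$.

\begin{Prop}\label{prop:cohopf}
Let $N\ge4$ and let $H$ be a twist-saturated normal subgroup of $G$. In every measurable embedding coupling of $H$ into itself, the two actions have a common fundamental domain. In particular, it is a measure equivalence coupling.
\end{Prop}

\begin{proof}
Let $Y\subseteq G$ be a transversal for $H$. As $H$ is normal, $Y$ is a fundamental domain for both left and right multiplication. So $\Phi^{-1}(Y)$ is a fundamental domain for both actions.
\end{proof}

\begin{restated}{Corollary~\ref{cor:ME}}
Let $N\ge4$ and let $H\le G$ be twist-saturated. A countable group $\Lambda$ that is measure equivalent to $H$ is virtually isomorphic to $H$. If $H$ is normal, it suffices that $\Lambda$ and $H$ measurably embed into each other.
\end{restated}

\begin{proof}
Suppose that $g\in G$ has a finite orbit under conjugation by $H$. For each sphere $s$, it centralises a nonabelian subgroup of $H\cap T_s$. This subgroup lies in $T_s\cap T_{gs}$, so $gs=s$ by Lemma~\ref{lem:fixed}. Hence $g=1$.

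We now apply the following form of Furman's argument \cite{Fur}, given in \cite[Theorem~3.5]{Kid11}. Assume that every nontrivial element of $G$ has infinitely many conjugates under $H$, and that every self measure equivalence coupling of $H$ maps equivariantly to $G$. Then for every measure equivalence coupling $\Sigma$ of $H$ and $\Lambda$, there are a homomorphism $\rho:\Lambda\to G$ and a map $\Phi:\Sigma\to G$ with $\Phi((h,\lambda)\sigma)=h\Phi(\sigma)\rho(\lambda)^{-1}$. The second assumption holds by Theorem~\ref{thm:main}.

Choose $g$ such that $\Phi^{-1}(g)$ has positive measure. This measure is finite, because the $H$-translates of $\Phi^{-1}(g)$ are disjoint. The group $\ker\rho$ acts freely on this set with a fundamental domain, so it is finite. All fibres over $Hg\rho(\Lambda)$ have the same measure, and both $H$ and $\Lambda$ have finite covolume. So this double coset consists of finitely many $H$-orbits and of finitely many $\Lambda$-orbits. This means that $g^{-1}Hg$ and $\rho(\Lambda)$ are commensurable.

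Finally, let $H$ be normal, and take measurable embedding couplings of $H$ into $\Lambda$ and of $\Lambda$ into $H$. Their composition is a measure equivalence coupling, by Proposition~\ref{prop:cohopf}. The measure of its source fundamental domain is the product of those of the two couplings (see \cite[Section~2.2]{Gur}). So both are finite, and $\Lambda$ is measure equivalent to $H$.
\end{proof}

\begin{restated}{Corollary~\ref{cor:orbits}}
Let $N\ge4$. For two free probability measure-preserving actions of a twist-saturated normal subgroup of $G$ on the same space, inclusion of orbits implies equality of orbits.
\end{restated}

\begin{proof}
We argue as in \cite{Gur}. Let $\Omega\subseteq X\times X$ be the orbit relation of $\Gamma$, with its usual measure. Let $H$ act on the first coordinate and $\Gamma$ on the second. This is a measurable embedding coupling \cite[Remark~2.36]{DKLMT}. The diagonal is a fundamental domain for $\Gamma$, of measure $1$. By Proposition~\ref{prop:cohopf}, a fundamental domain for $H$ also has measure $1$. The $H$-translates of the diagonal are disjoint, so they cover $\Omega$ up to a null set. This says that the orbits coincide.
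\end{proof}

\begin{restated}{Theorem~\ref{thm:rank}}
Let $N\ge3$. The group $F_2^k$ measurably embeds into $\Out(F_N)$ if and only if $k\le2N-4$.
\end{restated}

\begin{proof}
The twist groups of a product rose generate a subgroup isomorphic to $F_2^{2N-4}$. Conversely, a measurable embedding of $F_2^k$ gives a proper cocycle to $G$. If $k\ge2N-4$, then $k=2N-4$ by Proposition~\ref{prop:triangular}.
\end{proof}

\begin{thebibliography}{DKLMT22}
\small
\bibitem[AGH26]{AGH} A.~Abgrall, A.~Gurieva and C.~Horbez. Algebraic and measurable embeddings between square-free right-angled Artin groups. arXiv:2609.15733.
\bibitem[ADR00]{ADR} C.~Anantharaman-Delaroche and J.~Renault. \emph{Amenable groupoids}. Monogr. Enseign. Math. 36, 2000.
\bibitem[BGH22]{BGH} M.~Bestvina, V.~Guirardel and C.~Horbez. Boundary amenability of $\Out(F_N)$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55, 2022.
\bibitem[Bow08]{Bow} B.~Bowditch. Tight geodesics in the curve complex. \emph{Invent. Math.} 171, 2008.
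\bibitem[BW22]{BW} M.~Bridson and R.~Wade. Direct products of free groups in $\Aut(F_N)$. arXiv:2209.01123.
\bibitem[Bro82]{Bro} K.~Brown. \emph{Cohomology of groups}. Springer, 1982.
\bibitem[CK15]{CK} I.~Chifan and Y.~Kida. OE and $W^*$ superrigidity results for actions by surface braid groups. \emph{Proc. Lond. Math. Soc.} 111, 2015.
\bibitem[DKLMT22]{DKLMT} T.~Delabie, J.~Koivisto, F.~Le~Ma\^itre and R.~Tessera. Quantitative measure equivalence between amenable groups. \emph{Ann. H. Lebesgue} 5, 2022.
\bibitem[DFG82]{DFG} J.~Dyer, E.~Formanek and E.~Grossman. On the linearity of automorphism groups of free groups. \emph{Arch. Math.} 38, 1982.
\bibitem[FH07]{FH} B.~Farb and M.~Handel. Commensurations of $\Out(F_n)$. \emph{Publ. Math. IH\'ES} 105, 2007.
\bibitem[Fur99]{Fur} A.~Furman. Gromov's measure equivalence and rigidity of higher rank lattices. \emph{Ann. of Math.} 150, 1999.
\bibitem[Gab02]{Gab} D.~Gaboriau. Invariants $\ell^2$ de relations d'\'equivalence et de groupes. \emph{Publ. Math. IH\'ES} 95, 2002.
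\bibitem[GaL09]{GabL} D.~Gaboriau and R.~Lyons. A measurable-group-theoretic solution to von Neumann's problem. \emph{Invent. Math.} 177, 2009.
\bibitem[GH21]{GH} V.~Guirardel and C.~Horbez. Measure equivalence rigidity of $\Out(F_N)$. arXiv:2103.03696.
\bibitem[GH22]{GHb} V.~Guirardel and C.~Horbez. Boundaries of relative factor graphs and subgroup classification for automorphisms of free products. \emph{Geom. Topol.} 26, 2022.
\bibitem[GHL22]{GHL} V.~Guirardel, C.~Horbez and J.~L\'ecureux. Cocycle superrigidity from higher rank lattices to $\Out(F_N)$. \emph{J. Mod. Dyn.} 18, 2022. arXiv:2005.07477.
\bibitem[GL07]{GL} V.~Guirardel and G.~Levitt. Deformation spaces of trees. \emph{Groups Geom. Dyn.} 1, 2007.
\bibitem[GL17]{GLjsj} V.~Guirardel and G.~Levitt. JSJ decompositions of groups. \emph{Ast\'erisque} 395, 2017.
\bibitem[Gur26]{Gur} A.~Gurieva. Self measurable embeddings of mapping class groups. arXiv:2610.12054.
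\bibitem[Ham09]{Ham} U.~Hamenst\"adt. Geometry of the mapping class groups I: boundary amenability. \emph{Invent. Math.} 175, 2009.
\bibitem[HHW19]{HHW} S.~Hensel, C.~Horbez and R.~Wade. Rigidity of the Torelli subgroup in $\Out(F_N)$. arXiv:1910.10189.
\bibitem[Hor14]{Hor} C.~Horbez. The Tits alternative for the automorphism group of a free product. arXiv:1408.0546.
\bibitem[HW20]{HW} C.~Horbez and R.~Wade. Commensurations of subgroups of $\Out(F_N)$. \emph{Trans. Amer. Math. Soc.} 373, 2020.
\bibitem[Kai03]{Kai} V.~Kaimanovich. Double ergodicity of the Poisson boundary and applications to bounded cohomology. \emph{Geom. Funct. Anal.} 13, 2003.
\bibitem[Kid08]{Kid08} Y.~Kida. The mapping class group from the viewpoint of measure equivalence theory. \emph{Mem. Amer. Math. Soc.} 196, 2008.
\bibitem[Kid10]{Kid10} Y.~Kida. Measure equivalence rigidity of the mapping class group. \emph{Ann. of Math.} 171, 2010.
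\bibitem[Kid11]{Kid11} Y.~Kida. Rigidity of amalgamated free products in measure equivalence. \emph{J. Topol.} 4, 2011.
\bibitem[Kla22]{Kla} E.~Klarreich. The boundary at infinity of the curve complex and the relative Teichm\"uller space. \emph{Groups Geom. Dyn.} 16, 2022.
\bibitem[Lev05]{Lev} G.~Levitt. Automorphisms of hyperbolic groups and graphs of groups. \emph{Geom. Dedicata} 114, 2005.
\bibitem[MS04]{MS} N.~Monod and Y.~Shalom. Cocycle superrigidity and bounded cohomology for negatively curved spaces. \emph{J. Differential Geom.} 67, 2004.
\bibitem[OW80]{OW} D.~Ornstein and B.~Weiss. Ergodic theory of amenable group actions I: the Rohlin lemma. \emph{Bull. Amer. Math. Soc.} 2, 1980.
\bibitem[Rey12]{Rey} P.~Reynolds. Reducing systems for very small trees. arXiv:1211.3378.
\bibitem[Zim78]{Zim} R.~Zimmer. Amenable ergodic group actions and an application to Poisson boundaries of random walks. \emph{J. Funct. Anal.} 27, 1978.
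\end{thebibliography}

\end{document}
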